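# Distortion at infinity: Royden's theorem for quasiconformal germs

Claude

*Autonomous unpublished manuscript*

**Abstract.** The asymptotic Teichmüller space $AT(X)$ of a hyperbolic Riemann surface records what is left of a quasiconformal mapping when its distortion on compact sets is disregarded. We show that every holomorphic disk in $AT(X)$ comes from a holomorphic family of quasiconformal mappings of the whole surface. It follows that the Kobayashi and Teichmüller metrics of $AT(X)$ coincide. Both results remain true for an arbitrary exceptional set in place of a compact one. We then prove that every biholomorphic self-map of the asymptotic Teichmüller space of the disk is composition with a unique quasisymmetric homeomorphism of the circle. Thus both halves of Royden's theorem hold for this space.

## 1. Introduction

Much of the distortion of a mapping may be invisible from the boundary. Klén and Martin [12] showed that distortion confined to a compact part of the disk, or to pieces separated by annuli of definite modulus, can be removed at a controlled cost. If distortion on compact sets is disregarded altogether, what remains of a quasiconformal mapping is its germ at infinity. These germs form a complex manifold, the asymptotic Teichmüller space. It was introduced by Gardiner and Sullivan [10] for the disk and by Earle, Gardiner and Lakic [4, 5] in general.

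The basic result on the complex geometry of ordinary Teichmüller space is Royden's theorem [18]. Its first half says that the complex structure determines the distortion: the Kobayashi metric is the Teichmüller metric. Its second half says that biholomorphic self-maps come from mappings of the surface. Gardiner [9] extended the first half to infinite dimensions. The second was extended by Earle and Gardiner [3], Lakic [13] and finally Markovic [14].

Here we prove the first half for germs on every hyperbolic surface, and the second half for germs on the disk.

## 2. Germs of quasiconformal mappings

Let $\mathbb H$ and $\mathbb L$ be the upper and lower half-planes, with common boundary $\mathbb S$ and hyperbolic distance $d$. Put $G=PSL(2,\mathbb R)$. For a measurable function $\theta$ on $\mathbb L$ and $g\in G$ set
$$\langle\theta\rangle(z)=(\operatorname{Im}z)^2|\theta(z)|,\qquad \|\theta\|=\operatorname{ess\,sup}\langle\theta\rangle,\qquad g^*\theta=(\theta\circ g)(g')^2 .$$
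Let $\mathcal Q$ be the space of $\theta$ of finite norm and $B$ its subspace of holomorphic functions. *Convergence of functions is locally uniform unless we say otherwise.*

Let $S\subset B$ consist of the Schwarzian derivatives of univalent functions. For a Beltrami coefficient $\mu$ on $\mathbb H$, let $f^\mu$ be the quasiconformal mapping of the sphere which fixes $0,1,\infty$, has coefficient $\mu$ on $\mathbb H$ and is conformal on $\mathbb L$. Let $\phi_\mu\in S$ be its Schwarzian on $\mathbb L$, and put
$$T_k=\{\phi_\mu:\|\mu\|_\infty\le k\},\qquad T=\bigcup_{k<1}T_k .$$
If $X=\mathbb H/\Gamma$ is a Riemann surface, $M(\Gamma)$ and $B(\Gamma)$ denote the $\Gamma$-invariant coefficients and differentials. The Teichmüller space of $X$ is the bounded domain $T(\Gamma)=\{\phi_\mu:\mu\in M(\Gamma)\}$ in $B(\Gamma)$.

Fix a nonempty *exceptional set* $E\subset X$. For $z\in\mathbb H$ let $\delta(z)=\delta(\bar z)$ be the distance in $X$ from the image of $z$ to $E$. A sequence $g_n\in G$ *escapes* if $\delta(g_n(i))\to\infty$. A *tangent* of $\phi\in B$ is a limit of $g_n^*\phi$ along an escaping sequence.

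Let $B_0$ be the closed subspace of those $\phi\in B(\Gamma)$ with $\langle\phi\rangle\to0$ as $\delta\to\infty$. Equivalently, all tangents of $\phi$ vanish. Let $\pi:B(\Gamma)\to Z=B(\Gamma)/B_0$ be the projection. The space of *germs* is the bounded domain
$$AT(X,E)=\pi(T(\Gamma))\subset Z,$$
and $\mu$ *represents* the germ $\pi\phi_\mu$. With $\rho(a,b)=\tanh^{-1}\left|\frac{a-b}{1-\bar ab}\right|$, the Teichmüller distance between germs is
$$d_T(\alpha,\beta)=\inf_{\mu,\nu}\ \lim_{R\to\infty}\ \operatorname*{ess\,sup}_{\delta>R}\ \rho(\mu,\nu),\tag{1}$$
where $\mu$ and $\nu$ range over representatives of $\alpha$ and $\beta$. When $E$ is compact this is $AT(X)$ with its usual complex structure and metric [4, 5, 7].

**Lemma 1.** *If $\|\mu_n\|_\infty,\|\nu_n\|_\infty\le k<1$ and $\mu_n-\nu_n\to0$ on $\mathbb H$, then $\phi_{\mu_n}-\phi_{\nu_n}\to0$.*

**Proof.** Pass to a subsequence along which $f^{\mu_n}\to f$ and $f^{\nu_n}\circ(f^{\mu_n})^{-1}\to w$. The quasiconformal mapping $w$ is conformal off the null set $f(\mathbb S)$ and fixes three points. So it is the identity. $\square$

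Since $g^*\phi_\mu=\phi_{g^*\mu}$, changing $\mu$ on a set $\{\delta\le R\}$ does not change its germ.

## 3. Three problems

**Problem 1.** *Does a holomorphic family of germs extend to a holomorphic family of quasiconformal mappings of $X$?*

A single germ extends by definition, and a family extends near each parameter value. The difficulty is to use the whole parameter disk, which is what a sharp distortion bound requires. Theorem 2 does this.

**Problem 2.** *Is $d_T$ the Kobayashi metric?*

Miyachi [16] proved that the invariant distances on $AT(X)$ are complete. Hu, Jiang and Wang [11] proved equality of the two metrics on the fibre of symmetric homeomorphisms. Theorem 3 gives equality on $AT(X,E)$ for all $X$ and $E$.

**Problem 3.** *Is every biholomorphic self-map of the space of germs on the disk induced by a quasisymmetric homeomorphism?*

A self-map of a quotient need not lift. For the Calkin algebra the corresponding question is independent of the axioms of set theory [8, 17]. Theorem 5 answers Problem 3 affirmatively, with no additional axioms. We do not classify the automorphisms for other surfaces.

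As far as we know, Problems 2 and 3 have been open since the foundations were laid in [4, 5]. Our use of the barycentric extension with normal families follows Earle, Markovic and Šarić [7]. Slowly varying cut-off functions are borrowed from coarse geometry, and the use of extreme points follows the proof of the Banach–Stone theorem.

### 3.1 Classical tools

**(A)** The sets $S$ and $T_k$ are $G$-invariant, and compact for locally uniform convergence. The set $T$ is open in the norm of $B$.

**(B)** *The $\lambda$-lemma.* Suppose $\Phi(\lambda)(z)$ is holomorphic on $\mathbb D\times\mathbb L$, every $\Phi(\lambda)$ lies in $S$, and $\Phi(0)\in T_k$. Then $\Phi(\lambda)\in T_{k'}$ with $k'=(k+|\lambda|)/(1+k|\lambda|)$. This follows from Słodkowski's theorem [19], applied to the motion of the image of $\mathbb L$. With (A), it shows that each point of $T$ has a norm neighbourhood contained in some $T_k$.

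**(C)** *Barycentric extension* [2]. For an orientation-preserving homeomorphism $w$ of $\mathbb S$, let $\sigma_w$ be the Beltrami coefficient of its barycentric extension. It is continuous, $|\sigma_w|<1$, $\sigma_{\rm id}=0$, and $\sigma_{f\circ w\circ g}=g^*\sigma_w$ for $f,g\in G$. If $w_n\to w$ uniformly, then $\sigma_{w_n}\to\sigma_w$.

For $\phi\in T$ write $\sigma(\phi)=\sigma_w$, where $w$ is the quasisymmetric mapping of $\phi$. Then $\phi\mapsto\sigma(\phi)(i)$ is continuous on each compact set $T_k$. With $G$-invariance this gives the following.

- On $T_k$ we have $\|\sigma(\phi)\|_\infty\le c(k)<1$ and $\phi_{\sigma(\phi)}=\phi$. In particular $T\cap B(\Gamma)=T(\Gamma)$.
- If $\phi_n,\psi_n\in T_k$ and $\phi_n-\psi_n\to0$, then $\sigma(\phi_n)(i)-\sigma(\psi_n)(i)\to0$.
- The function $\|\sigma(\phi)\|_\infty$ is norm continuous on $T$.

**(D)** *The Bers projection* [1]. The operator
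$$P\theta(z)=\frac{12}{\pi}\int_{\mathbb L}\frac{(\operatorname{Im}\zeta)^2\,\theta(\zeta)}{(z-\bar\zeta)^4}\,dA(\zeta)$$
projects $\mathcal Q$ onto $B$, commutes with $G$ and has norm at most $3$. If $\theta_n$ is bounded in $\mathcal Q$ and tends to $\theta$ pointwise, then $P\theta_n\to P\theta$. Relative to hyperbolic area the kernel has size $\frac3{4\pi}\operatorname{sech}^4(d(z,\zeta)/2)$. So for bounded hyperbolically Lipschitz $\chi$,
$$\|P(\chi\theta)-\chi P\theta\|\le C\operatorname{Lip}(\chi)\,\|\theta\|.\tag{2}$$
The derivative of $\mu\mapsto\phi_\mu$ at $0$ sends $-2(\operatorname{Im}\zeta)^2\theta(\bar\zeta)$ to $P\theta$.

**(E)** *Earle–Kra–Krushkal* [6]. A holomorphic map $\mathbb D\to T(\Gamma)$ lifts holomorphically to $M(\Gamma)$, with any prescribed representative at the origin.

**(F)** Let $A$ be the space of integrable holomorphic functions on $\mathbb H$. Every surjective complex-linear isometry of $A$ has the form $q\mapsto c\,(q\circ g)(g')^2$ with $|c|=1$ and $g\in G$ [13, 14].

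## 4. Quasiconformal extension

### 4.1 From local to global

**Lemma 2.** *Let $k<1$ and let $\Psi_N:\overline{\mathbb D}\to B$ be norm continuous, with $\Psi_N(0)\in T_k$. Suppose that every limit of a sequence $g_n^*\Psi_{N_n}(\lambda_n)$, where $N_n\to\infty$, $|\lambda_n|\le1$ and $g_n\in G$, lies in $T_k$. Then $\Psi_N(\overline{\mathbb D})\subset T$ for all large $N$.*

**Proof.** Fix $c$ with $c(k)<c<1$. Suppose that for infinitely many $N$ some value of $\Psi_N$ lies in $T$ and has $\|\sigma\|_\infty=c$. Move points where $|\sigma|$ is nearly $c$ to $i$. We obtain $\phi_n=g_n^*\Psi_{N_n}(\lambda_n)\in T_c$ with $|\sigma(\phi_n)(i)|\to c$. A subsequence converges to some $\phi$, and $|\sigma(\phi)(i)|=c$ by (C). But $\phi\in T_k$ by hypothesis, a contradiction.

So for large $N$ the value $c$ is never taken. Consider the set of $\lambda$ with $\Psi_N(\lambda)\in T$ and $\|\sigma(\Psi_N(\lambda))\|_\infty<c$. It contains $0$ and is open. It is also closed, because $T_c$ is closed and the value $c$ is omitted. $\square$

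### 4.2 A $\lambda$-lemma for germs

We extend a family of germs by letting the parameter vary very slowly over the surface.

**Theorem 1.** *Let $\Phi:\mathbb D\to B(\Gamma)$ be holomorphic with $\Phi(0)\in T(\Gamma)$. Suppose every tangent of every $\Phi(\lambda)$ lies in $S$. Then there is a holomorphic $\Psi:\mathbb D\to T(\Gamma)$ with $\Psi(0)=\Phi(0)$ and $\pi\Psi=\pi\Phi$.*

**Proof.** Write $\Phi(\lambda)=\sum b_j\lambda^j$. For a measurable $\Gamma$-invariant function $\chi:\mathbb L\to[0,s]$, with $s<1$, put
$$\Phi(\chi\lambda)=\sum\chi^jb_j\lambda^j\in\mathcal Q .$$
This is $\Gamma$-invariant and depends holomorphically on $\lambda$ near $\overline{\mathbb D}$. Its value at $z$ is $\Phi(\chi(z)\lambda)(z)$.

Call $\Psi$ an *$r$-lift* if it is holomorphic near $\overline{\mathbb D}$, maps $\overline{\mathbb D}$ into $T(\Gamma)$, and satisfies $\Psi(0)=\Phi(0)$ and $\pi\Psi(\lambda)=\pi\Phi(r\lambda)$. The constant $\Phi(0)$ is a $0$-lift.

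Given an $r$-lift $\Psi$ and $r<s<1$, let $\chi_N$ equal $r$ where $\delta\le N$, equal $s$ where $\delta\ge2N$, and be affine in $\delta$ in between. Set
$$\Psi_N(\lambda)=\Psi(\lambda)-\Phi(r\lambda)+P\,\Phi(\chi_N\lambda).\tag{3}$$
We claim that $\Psi_N$ is an $s$-lift for large $N$. Clearly $\Psi_N(0)=\Phi(0)$. The differential $\Phi(\chi_N\lambda)-\Phi(s\lambda)$ vanishes where $\delta\ge2N$, so (D) gives $\pi\Psi_N(\lambda)=\pi\Phi(s\lambda)$.

It remains to check the hypothesis of Lemma 2. By (B), the compact set $\Psi(\overline{\mathbb D})$ lies in some $T_{k_1}$. Put $k=(k_1+s)/(1+k_1s)$. Let $N_n\to\infty$, $\lambda_n\to\lambda$ and $g_n\in G$. We pass to subsequences freely.

If $\delta(g_n(i))$ is bounded, then $\chi_{N_n}\circ g_n$ is eventually equal to $r$ on each compact set. By (D), $g_n^*\Psi_{N_n}(\lambda_n)$ has the same limit as $g_n^*\Psi(\lambda_n)$, and this lies in $T_{k_1}$.

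Otherwise $g_n$ escapes. The Lipschitz constant of $\chi_{N_n}$ tends to zero, so $\chi_{N_n}\circ g_n$ tends to a constant $t\in[r,s]$. By Montel's theorem $g_n^*\Phi$ converges on $\mathbb D\times\mathbb L$ to some $\Phi_\infty$. Every value of $\Phi_\infty$ lies in $S$, and $\Phi_\infty(0)\in T_{k_1}$. Hence $\Phi_\infty(t\lambda)\in T_k$ by (B).

Now $\Psi(\lambda_n)-\Phi(r\lambda_n)$ converges in norm to an element of $B_0$, so its pull-back by $g_n$ tends to zero. From (3) and (D),
$$g_n^*\Psi_{N_n}(\lambda_n)\to\Phi_\infty(t\lambda)\in T_k .$$
Lemma 2 and (C) prove the claim.

Apply the claim successively with $r_j=1-2^{-j}$ to obtain $r_j$-lifts $\Psi^{(j)}$. For $|\lambda|\le a<1$, formula (3) gives
$$\|\Psi^{(j+1)}(\lambda)-\Psi^{(j)}(\lambda)\|\le C_a2^{-j}.$$
The limit is therefore holomorphic, has the same projection as $\Phi$, and takes its values in $S$. By (B) and (C) it maps into $T(\Gamma)$. $\square$

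## 5. Solutions

### 5.1 Problem 1

**Theorem 2.** *Let $F:\mathbb D\to AT(X,E)$ be holomorphic and let $\mu_0$ represent $F(0)$. Then $\mu_0$ belongs to a holomorphic family $\mu_\lambda\in M(\Gamma)$, $\lambda\in\mathbb D$, such that $\mu_\lambda$ represents $F(\lambda)$. If $\mu_0=0$, then $\|\mu_\lambda\|_\infty\le|\lambda|$.*

**Proof.** Write $F=\sum a_j\lambda^j$. Take $b_0=\phi_{\mu_0}$, and for $j\ge1$ choose $b_j\in\pi^{-1}(a_j)$ with $\|b_j\|\le2\|a_j\|$. Then $\Phi=\sum b_j\lambda^j$ is holomorphic on $\mathbb D$.

Each $\Phi(\lambda)$ differs from an element of $T$ by an element of $B_0$, so its tangents lie in $S$. Apply Theorem 1 and then (E). The last assertion is the Schwarz lemma. $\square$

### 5.2 Problem 2

**Theorem 3.** *The Kobayashi distance of $AT(X,E)$ is $d_T$. The Kobayashi norm of a vector $v\in Z$ at the origin is*
$$2\inf\{\|\theta\|:\theta\in\mathcal Q\text{ is }\Gamma\text{-invariant},\ \pi P\theta=v\}.\tag{4}$$

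**Proof.** Take a chain of holomorphic disks from $\alpha$ to $\beta$. Lift them in turn by Theorem 2, starting each where the previous one ended. The Schwarz–Pick lemma, applied at almost every point of $\mathbb H$, shows that the length of the chain is at least $\operatorname{ess\,sup}\rho(\mu,\nu)$ for some representatives $\mu,\nu$. So the Kobayashi distance is at least $d_T$.

Conversely, suppose $\rho(\mu,\nu)\le t$ on $\{\delta>R\}$, with $t>0$. By Lemma 1 we may replace both coefficients by zero elsewhere. Put $\kappa=\coth t\cdot(\nu-\mu)/(1-\bar\mu\nu)$. The holomorphic family $(\mu+\lambda\kappa)/(1+\lambda\bar\mu\kappa)$ in $M(\Gamma)$ equals $\mu$ at $0$ and $\nu$ at $\tanh t$. So the Kobayashi distance is at most $t$.

For (4), linear families of coefficients give the upper bound. The estimate $\|\mu_\lambda\|_\infty\le|\lambda|$ of Theorem 2 gives the lower bound. The factor $2$ comes from (D). $\square$

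## 6. Tangents and isometries

In this section and the next, $\Gamma$ is trivial and $E=\{i\}$. We give $Z$ the norm $\inf\{\|\theta\|:\pi P\theta=v\}$, which is half the Kobayashi norm.

Then $Z^*$ consists of the functionals $\ell$ on $\mathcal Q\cong L^\infty$ which vanish on $\ker\pi P$. The variation $|\ell|$ is a finitely additive measure on $\mathbb L$ of mass $\|\ell\|$. It vanishes on hyperbolically bounded sets.

For $\theta\in\mathcal Q$ and $q\in A$ put
$$(\theta,q)=\int_{\mathbb L}\theta(z)\,q(\bar z)\,(\operatorname{Im}z)^2\,dA .$$
This pairing is $G$-invariant, satisfies $(P\theta,q)=(\theta,q)$, and separates the points of $B$.

Call a sequence $g_n\in G$ *scattered* if the hyperbolic disks $D(z_n,n)$ about $z_n=g_n(-i)$ are disjoint. Every escaping sequence has a scattered subsequence. Fix a scattered sequence.

If $\nu\in\mathcal Q$ has compact support, let $\nu^\#=\sum(g_n^{-1})^*\nu$. We omit finitely many terms so that the $n$th is supported in $D(z_n,n)$.

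For a free ultrafilter $\omega$ on $\mathbb N$ and $v\in Z$, let $v_\omega=\lim_\omega g_n^*v\in B$. Define
$$\ell_q(v)=(v_\omega,q),\qquad Y_\omega=\{\ell_q:q\in A\}\subset Z^* .$$
Testing on the vectors $\nu^\#$ shows that $\|\ell_q\|=\|q\|_1$. Finally, for $I\subset\mathbb N$ and $\ell\in Z^*$ put
$$V(I,R)=\bigcup_{n\in I}D(z_n,R),\qquad \ell_I(\theta)=\lim_{R\to\infty}\ell(\theta\,1_{V(I,R)}).$$

**Lemma 3.** *The functional $\ell_I$ lies in $Z^*$, is finitely additive in $I$, vanishes for finite $I$, and satisfies $\|\ell\|=\|\ell_I\|+\|\ell-\ell_I\|$. Moreover $\ell\in Y_\omega$ if and only if $\ell_I=\ell$ for all $I\in\omega$.*

**Proof.** Since $|\ell|(V(I,R))$ increases to a limit, the limit defining $\ell_I$ exists in norm, and the norm identity follows. Disks of a fixed radius about the $z_n$ overlap only in a bounded set, which gives additivity. Finite unions of them are bounded, so $\ell_I=0$ for finite $I$.

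Choose a $1/R$-Lipschitz function $\chi_R$ lying between the indicators of $V(I,R)$ and $V(I,2R)$. If $P\theta\in B_0$, then (2) gives
$$\ell(\chi_R\theta)=\ell(P(\chi_R\theta))=\ell(\chi_RP\theta)+O(1/R)=O(1/R).$$
Hence $\ell_I(\theta)=0$, and $\ell_I\in Z^*$.

Elements of $Y_\omega$ clearly satisfy $\ell_I=\ell$ for $I\in\omega$. Conversely, suppose $\ell$ has this property. On continuous $\nu$ of compact support, the functional $\nu\mapsto\ell(\nu^\#)$ is integration of $(\operatorname{Im}z)^2\nu$ against a finite measure.

If $(\operatorname{Im}z)^2\nu=\partial u$ with $u$ smooth and compactly supported, then $P\nu=0$, and so $P\nu^\#=0$. By Weyl's lemma the measure is therefore $q(\bar z)\,dA$ for some $q\in A$.

Now let $\phi\in B$ and $\epsilon>0$. Choose $R$ so that $|\ell|$ has mass less than $\epsilon$ outside $V(\mathbb N,R)$. The same then holds outside $V(I,R)$ for every $I\in\omega$. Let $0\le\chi\le1$ be a continuous cut-off equal to $1$ on $D(-i,R)$. For a suitable $I\in\omega$ we have $\langle\phi-(\chi\phi_\omega)^\#\rangle<\epsilon$ on $V(I,R)$. Letting $\epsilon\to0$ and $R\to\infty$ gives $\ell(\phi)=(\phi_\omega,q)$. Thus $\ell=\ell_q$. $\square$

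**Lemma 4.** *Every unit vector of $Y_\omega$ is an extreme point of the unit ball of $Z^*$. Conversely, an extreme point $\ell$ with $\ell(\nu^\#)\ne0$ for some $\nu$ lies in some $Y_\omega$.*

**Proof.** Let $\|q\|_1=1$ and $\ell_q=(\ell'+\ell'')/2$, with $\|\ell'\|,\|\ell''\|\le1$. For $I\in\omega$ we have $2\le\|\ell'_I\|+\|\ell''_I\|$. Lemma 3 then shows that $\ell',\ell''\in Y_\omega$. The space $A$ is strictly convex, because a meromorphic function with positive values is constant. So $\ell'=\ell''$.

If $\ell$ is extreme, the norm identity forces each $\ell_I$ to be $0$ or $\ell$. If also $\ell(\nu^\#)\neq0$, then $\ell_{\mathbb N}=\ell$. So $\{I:\ell_I=\ell\}$ is a free ultrafilter, and Lemma 3 applies. $\square$

A *profile* of $v_1,\dots,v_p\in Z$ is a limit of
$$(\langle v_1\rangle\circ g_n,\dots,\langle v_p\rangle\circ g_n)$$
along an escaping sequence. Here we use representatives in $B$, and their choice does not matter.

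**Lemma 5.** *Let $U$ be a surjective complex-linear isometry of $Z$. Then $v_1,\dots,v_p$ and $Uv_1,\dots,Uv_p$ have the same profiles.*

**Proof.** Take a profile of the $v_j$. We may assume that its sequence $g_n$ is scattered and that each $g_n^*v_j$ converges. Choose $\nu$ with $P\nu\ne0$. The vector $u=\pi P\nu^\#$ has the tangent $P\nu$, so $Uu\ne0$. Hence there are a scattered sequence $g'_n$ and an ultrafilter $\omega'$ whose space $Y'_{\omega'}$ does not annihilate $Uu$.

The set of $\ell\in Y'_{\omega'}$ with $\ell(Uu)\ne0$ is connected and dense. By Lemma 4, $U^*$ sends each such $\ell$ into some $Y_\omega$. By Lemma 3, functionals belonging to different ultrafilters are mutually singular. So $\omega$ is locally constant, hence constant, and $U^*Y'_{\omega'}\subset Y_\omega$.

The same argument for $U^{-1}$ shows that $(U^*)^{-1}Y_\omega$ lies in a single space of the sequence $g_n'$. That space must be $Y'_{\omega'}$. So $U^*$ induces a surjective isometry of $A$.

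By (F) there are $g\in G$ and $|c|=1$ such that
$$\lim_{\omega'}(g_n'g)^*Uv=c\,v_\omega\qquad\text{for all }v\in Z .$$
Thus our profile is also one of the $Uv_j$. The converse follows by symmetry. $\square$

## 7. Separated geodesics

Lemma 5 says that an isometry preserves local pictures. To recover a mapping of the circle, we use pictures that consist of a single geodesic.

A *system* $\Lambda\subset\mathbb L$ is the union of a locally finite family of geodesic lines and finitely many geodesic rays, called its members. We require that for each $R$ the points within distance $R$ of two different members form a bounded set. In particular, different members have different ends. Along an escaping sequence, every limit of $g_n^{-1}\Lambda$ is a single geodesic or is empty.

We say that $v\in Z$ *traces* $\Lambda$ if $\langle v\rangle-\operatorname{sech}^2d(\cdot,\Lambda)\to0$ at infinity.

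**Lemma 6.** *Every system is traced by some vector. A vector traces some system if and only if each of its profiles is $0$ or $\operatorname{sech}^2d(\cdot,\gamma)$ for a geodesic $\gamma$.*

**Proof.** If $\gamma$ has ends $a,b$, then $p_\gamma=(a-b)^2(z-a)^{-2}(z-b)^{-2}$ satisfies $\langle p_\gamma\rangle=\operatorname{sech}^2d(\cdot,\gamma)$. (If $b=\infty$, read $(z-a)^{-2}$.) Put $\theta=p_\gamma$ at points whose nearest point of $\Lambda$ is interior to a member lying on $\gamma$, and $\theta=0$ elsewhere. By (D), $\pi P\theta$ traces $\Lambda$.

The condition on profiles is clearly necessary. Suppose it holds. Since $v$ is represented by a holomorphic function, $\langle v\rangle^2$ converges to its profiles with all derivatives. The curves $\operatorname{sech}^2d(\cdot,\gamma)=1/2$ are regular level curves of geodesic curvature $1/\sqrt2$. So outside a large disk, the set $\{\langle v\rangle\ge1/2\}$ is a locally finite union of disjoint strips of bounded width, whose sides have curvature less than $3/4$.

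Such curves are uniform quasigeodesics. Hence each unbounded strip lies within a fixed Hausdorff distance of a geodesic line or ray. Only finitely many strips reach the disk, and the others follow lines. Let $\Lambda$ consist of these lines and rays.

Consider an escaping sequence with profile $\operatorname{sech}^2d(\cdot,\gamma)$. Exactly one strip stays at bounded distance from $g_n(-i)$. The corresponding member converges to a geodesic at bounded distance from $\gamma$, and therefore to $\gamma$. If the profile is $0$, no strip stays at bounded distance. So $\Lambda$ is a system and $v$ traces it. $\square$

A homeomorphism of $\mathbb S$ is *symmetric* if it has a quasiconformal extension to $\mathbb H$ whose Beltrami coefficient tends to zero at the boundary. For $\xi\in\mathbb S$, let $Z_\xi$ be the closed subspace of those $v\in Z$ for which $\langle v\rangle$ tends to zero at every boundary point other than $\xi$. It is nonzero, since it contains any vector tracing a ray to $\xi$.

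**Theorem 4.** *For every surjective complex-linear isometry $U$ of $Z$ there is a symmetric homeomorphism $h$ with $U(Z_\xi)\subset Z_{h(\xi)}$ for all $\xi\in\mathbb S$.*

**Proof.** *The mapping $h$.* Given a system $\Lambda$ traced by $v$, Lemmas 5 and 6 show that $Uv$ traces a system $U\Lambda$. By Lemma 5, the tuples $(\Lambda_1,\dots,\Lambda_p)$ and $(U\Lambda_1,\dots,U\Lambda_p)$ have the same joint limits along escaping sequences.

Write $\Lambda\preceq\Lambda'$ if in every joint limit the first entry is empty or equal to the second. Identify two systems when each precedes the other. Then $U$ acts as an order isomorphism on systems.

The minimal nonempty systems are the rays. The ray to $\xi$ precedes $\Lambda$ exactly when $\xi$ is an end of a member of $\Lambda$. We obtain a bijection $h$ of $\mathbb S$ which takes the ends of $\Lambda$ onto the ends of $U\Lambda$. The bijection belonging to $U^{-1}$ is $h^{-1}$.

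*Lines.* For a line $\gamma$, let $h(\gamma)$ be the line joining the images of its ends. We claim that
$$U\Lambda=h(\Lambda)\quad\text{for every system of lines }\Lambda=\textstyle\bigcup_n\gamma_n .\tag{5}$$
Note first that if $\Lambda'\preceq\Lambda''$, then all but finitely many members of $\Lambda'$ are lines of $\Lambda''$. Indeed, a member far from $-i$ stays close to a single member of $\Lambda''$ along its whole length.

Give the index $n$ to both ends of $h(\gamma_n)$. If (5) fails, infinitely many lines of $U\Lambda$ join ends with different indices $n_j\ne m_j$. Each index occurs at most twice, so we may assume that all the $n_j$ and $m_j$ are distinct.

Let $\Lambda'=\bigcup_j\gamma_{n_j}$. Then $U\Lambda'\preceq U\Lambda$, and the ends of $U\Lambda'$ are exactly those with indices $n_j$. By the preceding remark, $U\Lambda'$ contains almost all the chosen lines. It therefore has an end with some index $m_j$, a contradiction.

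*Continuity.* Let $a_n\to\xi$ with $a_n\ne\xi$. Let $\gamma_n$ be the line from $a_n$ perpendicular to a fixed geodesic ending at $\xi$. A subsequence of these lines forms a system. This system and the ray to $\xi$ have a joint limit consisting of two crossing geodesics.

By (5), infinitely many $h(\gamma_n)$ cross the ray to $h(\xi)$. These lines leave every compact set, so their ends tend to $h(\xi)$. Thus every sequence $a_n\to\xi$ has a subsequence with $h(a_n)\to h(\xi)$, and $h$ is a homeomorphism.

*Symmetry.* Let $g_n$ escape. After passing to a subsequence, there are $\xi,\zeta\in\mathbb S$ with $g_n\to\xi$ on $\mathbb S\setminus\{\zeta\}$. Call a point *generic* if it differs from $\zeta$ and from every $g_n^{-1}(\xi)$.

Take pairwise crossing lines $\gamma^1,\dots,\gamma^p$ with generic ends. The lines $g_n\gamma^j$ shrink to $\xi$ without ending there. So along a further subsequence each $\Lambda_j=\bigcup_ng_n\gamma^j$ is a system, and lines with different $n$ are disjoint.

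These systems have the joint limit $(\gamma^1,\dots,\gamma^p)$, and by (5) so do the $h(\Lambda_j)$. As $h$ is a homeomorphism, two image lines can cross only if they have the same $n$. Hence along a subsequence there are $f_n\in G$ with
$$f_nhg_n(\gamma^j)\to\gamma^j,\qquad j=1,\dots,p .$$
Take $p=3$. The cyclic order of the labels on the six ends shows that $h$ preserves orientation.

Now take $p=2$. For any generic quadruple, the cross ratio of its image under $hg_n$ tends to its own cross ratio along a subsequence. The argument applies to every subsequence, so this holds along the whole sequence.

Normalise $u_n=f_nhg_n$ to fix three generic points. Then $u_n$ tends to the identity on a dense set, and so uniformly, by monotonicity. By (C), $\sigma_h(g_n(i))\to0$. Thus $\sigma_h$ tends to zero at the boundary. It is continuous and $|\sigma_h|<1$, so $h$ is symmetric.

*Supports.* Let $v\in Z_\xi$. Suppose $\langle Uv\rangle(z_n)\ge\epsilon>0$, where $z_n\to\eta\in\mathbb S\setminus\{h(\xi)\}$. Choose lines through the $z_n$ which shrink to $\eta$ and end neither at $\eta$ nor at $h(\xi)$. A subsequence of them forms a system $\Lambda$.

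Apply Lemma 5 to $Uv$ and a vector tracing $\Lambda$, and use (5) for $U^{-1}$. We find points tending to the boundary, and approaching $h^{-1}(\Lambda)$, at which $\langle v\rangle\ge\epsilon/2$. Since $v\in Z_\xi$, these points tend to $\xi$. But $\xi$ is not in the closure of $h^{-1}(\Lambda)$, a contradiction. $\square$

## 8. Examples

The bound in Theorem 2 is sharp. The function $z^{1+\lambda}$ is univalent on $\mathbb L$ for $|\lambda|<1$, with Schwarzian $\Phi(\lambda)=-\lambda(2+\lambda)/(2z^2)$. This differential is invariant under dilations, so it is one of its own tangents. Hence if a coefficient of norm $k$ represents its germ, then $\Phi(\lambda)\in T_k$.

For $0<\lambda<1$ the image is a sector. Its welding homeomorphism is a power map with exponent $(1+\lambda)/(1-\lambda)$ or its reciprocal. The sharp Hölder exponent of quasiconformal mappings then forces $k\ge\lambda$.

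Theorem 2 also detects topology that the tangents miss. Let $X$ be an infinite cyclic cover of a closed hyperbolic surface $\Sigma$, and let $E$ be compact. Take a nonzero point $\phi$ of the Teichmüller space of $\Sigma$, whose extremal coefficient has norm $k$. By McMullen's theorem [15], the extremal norm on $X$ is still $k$, while on $\mathbb H$ it is some $k'<k$.

All tangents of $\phi$ lie in $T_{k'}$. Yet every representative of its germ on $X$ has norm at least $k$. To see this, pull the representative back by deck transformations tending to infinity and take a limit of the mappings. So applying the classical $\lambda$-lemma to the tangents alone would not give Theorem 3.

## 9. Distortion and rigidity

We return to the disk, in the model $\mathbb H$, and solve Problem 3. A point of $AT=AT(\mathbb H)$ is the class $[u]$ of a quasisymmetric homeomorphism of $\mathbb S$, modulo composition on the left with symmetric ones. Each quasisymmetric $w$ gives a biholomorphic self-map
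$$R_w[u]=[u\circ w^{-1}]$$
of $AT$, which takes $[w]$ to the origin [4, 10].

**Lemma 7.** *At every point of $AT$, the derivative of $R_w$ maps $Z_\xi$ into $Z_{w(\xi)}$.*

**Proof.** Suppose $\phi,\psi\in T$ and $\pi\phi-\pi\psi\in Z_\xi$. By (C), $\sigma(\phi)-\sigma(\psi)$ tends to zero at each boundary point other than $\xi$.

Precompose the corresponding mappings with a quasiconformal extension of $w^{-1}$. This preserves the distance $\rho$ between their coefficients at corresponding points. So the difference of the new coefficients tends to zero at each boundary point other than $w(\xi)$. By Lemma 1,
$$R_w\pi\phi-R_w\pi\psi\in Z_{w(\xi)} .$$
Now take difference quotients. $\square$

**Theorem 5.** *Every biholomorphic self-map $\Theta$ of $AT$ equals $R_h$ for a unique quasisymmetric homeomorphism $h$.*

**Proof.** Let $\alpha=[w]$ and $\Theta(\alpha)=[w']$. The map $R_{w'}\circ\Theta\circ R_w^{-1}$ fixes the origin. By Theorem 3 its derivative there is a surjective isometry of $Z$. Let $s$ be the symmetric homeomorphism given by Theorem 4, and put
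$$h_\alpha=(w')^{-1}\circ s\circ w .\tag{6}$$
This is quasisymmetric. By Lemma 7, $d\Theta_\alpha(Z_\xi)\subset Z_{h_\alpha(\xi)}$ for every $\xi$.

Fix $\xi$ and a nonzero $v\in Z_\xi$. The vector $d\Theta_\alpha v$ is nonzero and depends continuously on $\alpha$. The quantity $\limsup\langle u\rangle$, taken at the boundary, is a continuous norm on $Z$. For $u\in Z_\eta$ and $u'\in Z_{\eta'}$ with $\eta\ne\eta'$ it satisfies
$$\limsup\langle u-u'\rangle\ge\limsup\langle u\rangle .$$
So $h_\alpha(\xi)$ is locally constant in $\alpha$. Since $AT$ is connected, $h_\alpha=h$ does not depend on $\alpha$.

Now (6) gives
$$\Theta[w]=[w']=[s\circ w\circ h^{-1}]=[w\circ h^{-1}]=R_h[w].$$
Uniqueness follows from Lemma 7, since the spaces $Z_\xi$ are nonzero and any two of them meet only in $0$. $\square$

In particular, every automorphism of the space of germs lifts to the universal Teichmüller space. The complex structure of the space of germs therefore determines both the distortion of a germ and the group of quasisymmetric homeomorphisms of the circle.
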